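\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,mathrsfs}
\usepackage{amsmath}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}

\begin{document}
\begin{center}
\bf ON THE COEFFICIENTS OF MULTIVALENT FUNCTIONS\\ WITH ASSIGNED ZEROS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textit{Let $f$ be holomorphic and $p$-valent in the unit disk. According to a conjecture of Goodman (1951), the Taylor coefficients of $f$ are dominated by those of an explicit rational function determined by the moduli of the zeros of $f$. We prove this conjecture, for all coefficients and all positions of the zeros, as soon as $p$ exceeds an absolute constant, and we find the cases of equality. For every $p$, we obtain the sharp bounds for the integral means and show that each function satisfies the conjecture from some index on. Bibliography: 12 titles.}

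\begin{center}
{\bf\Large Introduction}
\end{center}

Let $f(z)=\sum a_nz^n$ be a nonconstant holomorphic function in the disk $|z|<1$, let $n_f(w)$ be the number of roots of the equation $f(z)=w$, and let $p$ be a positive integer. The function $f$ is called $p$-valent if $n_f(w)\leq p$ for all $w$. It is called circumferentially mean $p$-valent if it satisfies the weaker condition
$$
\frac1{2\pi}\int_{-\pi}^{\pi}n_f(Re^{i\varphi})\,d\varphi\leq p,\qquad 0<R<\infty.\eqno(1)
$$
In either case $f$ has $s\leq p$ zeros, counted with multiplicity. Denote their moduli by $b_1,\ldots,b_s$, put $b_{s+1}=\ldots=b_p=1$, and set
$$
F(z)=\prod_{j=1}^pK_j(z)=\sum_{n=0}^\infty A_nz^n,\qquad K_j(z)=\frac{(b_j+z)(1+b_jz)}{(1-z)^2}.
$$
Since $K_j(z)=b_j+(1+b_j)^2z/(1-z)^2$, the function $F$ is a polynomial of degree $p$ in the Koebe function and is therefore $p$-valent. The functions $f$ and $F$ vanish at the origin to the same order $q\geq0$, and we normalize $f$ by $|a_q|=A_q$. For given $\mathbf b=(b_1,\ldots,b_p)$, the class of functions satisfying (1) and normalized in this way is denoted by $\mathscr M(\mathbf b)$. Together with $f$, it contains the rotations $\lambda f(e^{i\eta}z)$, $|\lambda|=1$, $\eta\in\mathbb R$.

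Goodman [1] conjectured that $|a_n|\leq A_n$ for every $p$-valent $f\in\mathscr M(\mathbf b)$ and every $n$; see also [2] and [3, Chap. 6]. (This should be distinguished from his other conjecture, which bounds $a_n$ in terms of $a_1,\ldots,a_p$ and is not considered here.) The inequality is known for special classes, such as typically real and starlike multivalent functions (see [1, 2]). For $p=1$, and more generally for a polynomial of degree at most $p$ in a univalent function, it follows from de Branges' theorem [4] and the Koebe estimates. For unrestricted $p$-valent functions with $p\geq2$, the published results known to us concern the order of growth and the asymptotic regularity of $a_n$. There are also sharp estimates of the modulus and of the first coefficients when $f$ has $p$ zeros at the origin or no zeros at all (see [5, Chaps. 3 and 5] and [6]). Our main result is the following.
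\smallskip

\textbf{Theorem 1.} \textit{There is an absolute constant $p_0$ such that, for all $p\geq p_0$, all $\mathbf b\in[0,1]^p$ and all $f\in\mathscr M(\mathbf b)$,}
$$
|a_n|\leq A_n,\qquad n>q.\eqno(2)
$$
\textit{Equality for some $n>q$ holds only if $f$ is a rotation of $F$.}
\smallskip

The constant $p_0$ is effective, but we have not computed it. For the finitely many valences $2\leq p<p_0$ the conjecture is not proved here in full. The next two statements, however, carry no restriction on $p$.
\smallskip

\textbf{Theorem 2.} \textit{Let $p\geq1$, $f\in\mathscr M(\mathbf b)$ and $0<r<1$. Then, for every convex nondecreasing function $\Phi$ and either choice of sign,}
$$
\int_{-\pi}^\pi\Phi(\pm\log|f(re^{i\theta})|)\,d\theta\leq\int_{-\pi}^\pi\Phi(\pm\log|F(re^{i\theta})|)\,d\theta .
$$
\textit{In particular, $|F(-r)|\leq|f(z)|\leq F(r)$ for $|z|=r$.}
\smallskip

\textbf{Corollary.} \textit{If $p\geq1$ and $f\in\mathscr M(\mathbf b)$ is not a rotation of $F$, then $\lim_{n\to\infty}|a_n|/A_n<1$. Thus every $f\in\mathscr M(\mathbf b)$ satisfies} (2) \textit{for all $n\geq n_0(f)$.}
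\smallskip

For $p=1$, $b_1=0$, Theorem 2 is Baernstein's theorem [7]. In that case, estimating the Cauchy integral by the integral mean gives the Bieberbach inequality only up to the factor $e/2$. The loss comes from the variation of the argument of $F(z)z^{-n}$ along the circle of integration. For large $p$, on the circle through the saddle point, this argument is almost constant wherever $|F|$ is not negligible. We show that replacing $F$ by $f$ then lowers the integral mean by more than it can lower the loss. When the saddle point is close to the origin, we use instead a termwise comparison of power series.

The theorems are proved in Sec. 2. The use of the Riesz rearrangement inequality on level sets in Lemma 1 follows an idea of Ferone and Volzone [8], who applied it to the fractional Laplacian. The comparison of integrals over arcs in a half-disk is in the spirit of [7]. De Branges' theorem is not used.

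\begin{center}
{\bf\Large \S1. Auxiliary constructions and estimates}
\end{center}

The letters $C$ and $c$ denote positive absolute constants, which may change from one occurrence to the next. The constants in the symbols $O(\cdot)$ are absolute as well. We write $g^*(z)=\overline{g(\bar z)}$, and $[z^k]g$ stands for the $k$th Taylor coefficient of $g$.

Let $f\in\mathscr M(\mathbf b)$. Write its zeros as $-b_je^{i\chi_j}$, $|\chi_j|\leq\pi$, and put $\chi_j=0$ if $b_j=0$ or $b_j=1$. Set
$$
B_j(z)=\frac{b_je^{i\chi_j}+z}{1+b_je^{-i\chi_j}z},\qquad B^0_j(z)=\frac{b_j+z}{1+b_jz},\qquad L(z)=2\sum_{j=1}^p\log\frac{1+b_jz}{1-z},
$$
so that $B_j=B_j^0\equiv1$ for $j>s$. Then
$$
f=\lambda e^{\ell}\prod_{j=1}^pB_j,\qquad F=e^L\prod_{j=1}^pB_j^0,
$$
where $|\lambda|=1$, the function $\ell$ is holomorphic in the disk, and $\ell(0)=L(0)=0$. A rotation of $f$ replaces $\ell(z)$ by $\ell(e^{i\eta}z)$. The functions $\re L(re^{i\theta})$ and $|B_j^0(re^{i\theta})|$ are even in $\theta$ and nonincreasing on $[0,\pi]$. Moreover, $|B_j(z)|=|B^0_j(e^{-i\chi_j}z)|$.
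\smallskip

{\bf Lemma 1.} {\it If $0<r<1$, $0<t<\pi$, and $E\subset[-\pi,\pi]$ has measure $2t$, then}
$$
\int_E\re\ell(re^{i\theta})\,d\theta\leq\int_{-t}^t\re L(re^{i\theta})\,d\theta,\eqno(3)
$$
$$
\int_E\log|f(re^{i\theta})|\,d\theta\leq\int_{-t}^t\log|F(re^{i\theta})|\,d\theta.\eqno(4)
$$
{\it In particular, $|f(z)|\leq F(|z|)$.}
\smallskip

{\it Proof.} Inequality (4) follows from (3) and the above properties of $|B_j|$ and $|B_j^0|$. The last assertion follows by letting $t\to0$. In proving (3), we may assume that $f$ is holomorphic in the closed disk and has no zeros on its boundary. The general case is obtained by normalizing $f(\rho z)$ and letting $\rho\to1$. Put $u(\theta)=\log|f(e^{i\theta})|=\re\ell(e^{i\theta})$. If $u$ is constant, then $\ell\equiv0$, while the right-hand side of (3) is nonnegative. So let $u$ be nonconstant. Being real analytic, it takes each value finitely many times.

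Let $u^\#$ be the symmetric decreasing rearrangement of $u$, and let $U$ be its Poisson integral. For $0\leq t\leq\pi$, set
$$
V(re^{it})=\int_{-t}^tU(re^{i\theta})\,d\theta,\qquad V_0(re^{it})=\int_{-t}^t\re L(re^{i\theta})\,d\theta.
$$
Both functions are harmonic in the upper half-disk, continuous in its closure, and zero on $[-1,1]$. We use the Riesz inequality on the circle [9]: if a kernel $P\geq0$ is even and nonincreasing on $[0,\pi]$, then the integral $\iint u_1(\theta)u_2(\varphi)P(\theta-\varphi)\,d\theta\,d\varphi$ does not decrease when $u_1,u_2$ are replaced by $u_1^\#,u_2^\#$. For the Poisson kernel it gives
$$
\int_E\re\ell(re^{i\theta})\,d\theta\leq V(re^{it})\quad\mbox{whenever }|E|=2t.\eqno(5)
$$
It remains to show that $V\leq V_0$.

Fix $t\in(0,\pi)$ and choose $R$ so that the set $E=\{u>\log R\}$ has measure $2t$. The mean of $f'/(f-w)$ over the circle $|w|=R$ equals $f'/f$ where $|f|>R$, and zero where $|f|<R$. Hence, on averaging the argument principle over this circle, we obtain from (1)
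$$
\int_E\re\frac{e^{i\theta}f'(e^{i\theta})}{f(e^{i\theta})}\,d\theta\leq2\pi p.
$$
For $j\leq s$, the contribution of the factor $B_j$ to the left-hand side is
$$
\int_E\frac{(1-b_j^2)\,d\theta}{|1+b_je^{i(\theta-\chi_j)}|^2}\geq\int_{-t}^t\frac{(1-b_j^2)\,d\theta}{|1+b_je^{i\theta}|^2}=2t-4\arg(1+b_je^{it}).
$$
The last expression vanishes for $b_j=1$. Therefore
$$
\int_E\frac{\partial\re\ell}{\partial r}(e^{i\theta})\,d\theta\leq2p(\pi-t)+4\sum_{j=1}^p\arg(1+b_je^{it})=2\im L(e^{it})=\frac{\partial V_0}{\partial r}(e^{it}).
$$
For this set $E$, relation (5) is an equality at $r=1$. Consequently,
$$
\limsup_{r\to1}\frac{V(e^{it})-V(re^{it})}{1-r}\leq\frac{\partial V_0}{\partial r}(e^{it}),\qquad0<t<\pi.
$$
Thus, for $\varepsilon>0$, the function $V-V_0-\varepsilon\im z$ cannot attain its maximum over the closed half-disk on the open semicircle. By the maximum principle it is nonpositive, and we let $\varepsilon\to0$. The lemma is proved.
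\smallskip

Split the difference $\ell-L$ into parts with real and with imaginary coefficients:
$$
\ell-L=\sigma+\tau,\qquad\sigma=\frac{\ell+\ell^*}2-L,\qquad\tau=\frac{\ell-\ell^*}2.
$$

{\bf Lemma 2.} {\it There is a finite measure $\mu\geq0$ on $[0,\pi]$ such that}
$$
-\sigma(z)=\int\frac{z(1-z^2)\,d\mu(t)}{(1-e^{it}z)^2(1-e^{-it}z)^2}=\sum_{k=1}^\infty kz^k\int\frac{\sin kt}{\sin t}\,d\mu(t).\eqno(6)
$$

{\it Proof.} The function $T(z)=-\int_0^z\sigma(\zeta)\,d\zeta/\zeta$ has real coefficients. By (3) with $E=[-t,t]$,
$$
2\im T(re^{it})=\int_{-t}^t\re(L-\ell)(re^{i\theta})\,d\theta\geq0,\qquad0<t<\pi.
$$
So $T$ is either zero or typically real. By Robertson's representation [10], $T(z)=\int z(1-2z\cos t+z^2)^{-1}d\mu(t)$ with a finite measure $\mu\geq0$. Since $-\sigma=zT'$, this gives (6).
\smallskip

Put $N(r)=rF'(r)/F(r)$. This function increases from $q$ to $\infty$ on the interval $0<r<1$.
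\smallskip

{\bf Lemma 3.} {\it There is an absolute constant $r_0\in(0,1/2)$ such that both assertions of Theorem 1 hold whenever $p\geq2$ and $q<n\leq N(r_0)$.}
\smallskip

{\it Proof.} Let $\ell_k$ and $L_k$ be the coefficients of $\ell$ and $L$; thus $L_1=2\sum(1+b_j)$. Applying (6) to the rotations of $f$, we get
$$
|L_k-\re(e^{ik\eta}\ell_k)|\leq k^2\bigl(L_1-\re(e^{i\eta}\ell_1)\bigr),\qquad\eta\in\mathbb R.
$$
In particular, $|\ell_1|\leq L_1$. After a rotation, $\ell_1=(1-\varepsilon)L_1$ with $0\leq\varepsilon\leq1$. The right-hand side is then at most $k^2L_1(\varepsilon+\eta^2/2)$. Taking $\eta=0$ and $\eta=\pm\sqrt\varepsilon/k$ (or letting $\eta\to0$ if $\varepsilon=0$), we find
$$
|\re\ell_k-L_k|\leq k^2L_1\varepsilon,\qquad|\im\ell_k|\leq2k^2L_1\sqrt\varepsilon.\eqno(7)
$$
We have $f=\lambda g_1\cdots g_p$, where
$$
g_j=B_jH_j,\qquad H_j(z)=\Bigl(\frac{1+b_jz}{1-z}\Bigr)^2e^{\psi_j(z)},\qquad\psi_j=\frac{2(1+b_j)}{L_1}(\ell-L).
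$$

We first estimate a single factor, omitting the index $j$. Let $c_k=[z^k]g$ and $d_k=[z^k]K$. Then $|c_0|=d_0=b$, and $d_k=k(1+b)^2$ for $k\geq1$. Put
$$
\kappa=b(1-b)(1-\cos\chi),\qquad\Delta=\kappa+b\varepsilon .
$$
We claim that
$$
\begin{array}{c}
|c_1|\leq d_1-\Delta/2,\qquad|c_2|\leq d_2-\varepsilon+C\Delta,\\[4pt]
|c_k|\leq d_k+C4^k(\kappa+\varepsilon),\quad k\geq1.
\end{array}\eqno(8)
$$

Since $[z]H=2(1+b)(1-\varepsilon)$, we have
$$
c_1=(1+b)\bigl[\varepsilon(1-b)+(1-\varepsilon)(1-b+2be^{i\chi})\bigr].
$$
Here $|1-b+2be^{i\chi}|^2=(1+b)^2-4\kappa$. Hence $|c_1|\leq d_1-2(1-\varepsilon)\kappa-2b\varepsilon$. As $\kappa\leq2b$, we have $2(1-\varepsilon)\kappa\geq\kappa/2-b\varepsilon$, and the first inequality in (8) follows.

In the disk $|z|\leq1/2$, relations (7) give $\psi=O(\sqrt\varepsilon)$ and $\psi+\psi^*=O(\varepsilon)$. Let $\widetilde B=B$ if $b\leq1/2$, and let $\widetilde B(z)=e^{-i\chi}B(z)=B^0(e^{-i\chi}z)$ otherwise. In the same disk, the first two derivatives of $\widetilde B$ with respect to $\chi$ are $O(b(1-b))$. Changing the sign of $\chi$ turns $\widetilde B$ into $\widetilde B^*$. Therefore $\widetilde B-B^0=O(\sqrt\kappa)$ and $\widetilde B+\widetilde B^*-2B^0=O(\kappa)$. For $\widetilde g=\widetilde BH$ we conclude that
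$$
\widetilde g-K=O(\sqrt{\kappa+\varepsilon}),\qquad\widetilde g+\widetilde g^{\,*}-2K=O(\kappa+\varepsilon).
$$
By Cauchy's inequalities, the real part of $[z^k]\widetilde g$ is $d_k+O(2^k(\kappa+\varepsilon))$, and its imaginary part is $O(2^k\sqrt{\kappa+\varepsilon})$. Since $d_k\geq1$, this proves the third inequality in (8).

For $b>1/2$, the second inequality follows from the third, because $\varepsilon\leq2\Delta$. Let $b\leq1/2$. Denote by $h_2$ and $h_2^0$ the coefficients of $z^2$ in $H$ and in $(1+bz)^2/(1-z)^2$. Then
$$
c_2=d_2-2(1+b)(1-b^2)\varepsilon+b\bigl[e^{i\chi}h_2-h_2^0-(1-b^2)(e^{-i\chi}-1)\bigr].
$$
The expression in square brackets has real part $O(\chi^2+\varepsilon)$ and imaginary part $O(|\chi|+\sqrt\varepsilon)$. Also, $1\leq2(1+b)(1-b^2)\leq d_2$. Thus $|\re c_2|\leq d_2-\varepsilon+C\Delta$ and $(\im c_2)^2\leq C\Delta$. As $d_2-\varepsilon\geq1$, the proof of (8) is complete.

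By (8), there is an absolute constant $M\geq1$ such that the moduli of the coefficients of $g_j$ do not exceed the corresponding coefficients of
$$
G_j(z)=K_j(z)-\frac12(\Delta_jz+\varepsilon z^2)\Psi(z),
$$
where
$$
\Psi(z)=\frac{1-2Mz}{1-Mz}=1-Mz-M^2z^2-\ldots
$$
Replacing the factors $K_j$ by $G_j$ one at a time, we obtain
$$
A_n-|a_n|\geq\frac12\sum_{j=1}^p[z^n]\bigl((\Delta_jz+\varepsilon z^2)\Psi W_j\bigr),\qquad W_j=\prod_{i<j}G_i\prod_{i>j}K_i.\eqno(9)
$$
Put $\rho=1/(4M)$ and $r_0=\rho^2/90$. We show that, for $n\leq N(r_0)$,
$$
[z^k](\Psi W_j)\geq\frac12[z^k]W_j,\qquad k\leq n-1.\eqno(10)
$$

Fix $j$. Since $\Delta_i\leq3b_i$, the $i$th factor of $W_j$ has the form $Q_i+z^2S_i$. Here $S_i$ has positive coefficients, and $Q_i(z)=b_i+e_iz+z^2/4$ with $1\leq e_i\leq4$. The zeros of $Q_i$ are real. The numbers $\nu_i=\rho Q_i'(\rho)/Q_i(\rho)$ satisfy
$$
2\geq\nu_i\geq\frac\rho{b_i+\rho}+\frac{\rho^2}9\geq\frac{r_0}{b_i+r_0}+10r_0.
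$$
On the other hand, $r_0K_i'(r_0)/K_i(r_0)\leq r_0/(b_i+r_0)+5r_0$ for all $i$. As $p\geq2$, it follows that
$$
n-1\leq N(r_0)-1\leq\sum_{i\neq j}\nu_i.\eqno(11)
$$
Multiplying out, we represent $W_j$ as a sum, over the sets $J\subset\{i:i\neq j\}$, of terms $z^{2(p-1-|J|)}Q_JS_J$. Here $Q_J=\prod_{i\in J}Q_i$, and $S_J$ has nonnegative coefficients. In view of (11) and the inequalities $\nu_i\leq2$, relation (10) will follow if
$$
[z^k](\Psi Q_J)\geq\frac12[z^k]Q_J\qquad\mbox{for }k\leq\sum_{i\in J}\nu_i.\eqno(12)
$$
By Darroch's theorem [11], if a polynomial $Q$ has nonnegative coefficients and only real zeros, then $[z^{k-1}]Q\leq[z^k]Q$ for all $k\leq Q'(1)/Q(1)$. For $Q(z)=Q_J(\rho z)$, this gives $[z^{k-1}]Q_J\leq\rho\,[z^k]Q_J$ in the range indicated in (12). Hence $[z^k]((1-2Mz)Q_J)\geq\frac12[z^k]Q_J$ in that range. Multiplication by $1/(1-Mz)$ yields (12).

From (9) and (10),
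$$
A_n-|a_n|\geq\frac14\sum_{j=1}^p\bigl(\Delta_j[z^{n-1}]W_j+\varepsilon[z^{n-2}]W_j\bigr)\geq0.
$$
For $n>q$, we have $[z^{n-1}]W_j>0$ if $b_j>0$, and $[z^{n-2}]W_j>0$ if $b_j=0$. So equality in (2) forces $\varepsilon=0$ and $\kappa_j=0$ for all $j$. Then $\ell=L$ by (7), and $B_j=B_j^0$. The lemma is proved.
\smallskip

From now on $r_0$ is fixed. For $r_0\leq r<1$ and $z=re^{i\theta}$, $|\theta|\leq\pi$, we use the notation
$$
x=\frac{|\theta|}{1-r},\qquad y=x\sqrt p,\qquad m=\Bigl(\frac{1-r}{|1-z|}\Bigr)^{2p}.
$$

{\bf Lemma 4.} {\it Let $p\geq1$, $f\in\mathscr M(\mathbf b)$ and $r_0\leq r<1$. Suppose that $f(r)=e^{-\delta}F(r)$ with $0\leq\delta\leq1$, and put $Y=\delta(1+y)^{12}$. At the points $z=re^{i\theta}$ where $Y\leq1$,}
$$
|f-F|+|f^*-F|\leq C\sqrt Y\,mF(r),\qquad|f+f^*-2F|\leq CYmF(r).\eqno(13)
$$
{\it Further, there is an absolute constant $x_0>0$ such that, for $x\leq x_0$,}
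$$
|f(z)f(\bar z)|\leq e^{-\delta}|F(z)|^2,\eqno(14)
$$
$$
\Bigl|\frac{d^k}{d\theta^k}\log f(re^{i\theta})\Bigr|\leq\frac{Cp}{(1-r)^k},\qquad k=2,3.\eqno(15)
$$

{\it Proof.} We have $\delta=\delta_0+\delta_1+\ldots+\delta_p$, where
$$
\delta_0=-\sigma(r)\geq0,\qquad\delta_j=\log\frac{B_j^0(r)}{|B_j(r)|}\geq0.
$$
Put $\omega_j=B_j^0(z)/B_j^0(r)$ and write
$$
f(z)=F(r)e^{L(z)-L(r)}(1+u_0)\prod_{j=1}^p(\omega_j+u_j),\eqno(16)
$$
$$
1+u_0=\exp\bigl(-\delta+\sigma(z)-\sigma(r)+\tau(z)-\tau(r)\bigr),\qquad\omega_j+u_j=\frac{B_j(z)}{B_j(r)}.
$$
Formula (16) gives $f^*$ if each $u_j$ is replaced by $u_j^*$, and it gives $F$ if each $u_j$ is replaced by zero. Note that $|\omega_j|\leq1$ and $|e^{L(z)-L(r)}|\leq m$.

We begin with $u_0$. The ratio of the values of the first integrand in (6) at $z$ and at $r$ is a product of six factors:
$$
\frac zr,\qquad\frac{1-z^2}{1-r^2},\qquad\frac{1-e^{\pm it}r}{1-e^{\pm it}z}\quad\mbox{(each twice)}.
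$$
Every one of them differs from $1$ by at most $x$, and the first has modulus $1$. Hence
$$
|\sigma(z)|\leq(1+x)^5|\sigma(r)|,\qquad|\sigma(z)-\sigma(r)|\leq((1+x)^6-1)|\sigma(r)|.\eqno(17)
$$
These inequalities hold for every function in $\mathscr M(\mathbf b)$. In particular, they hold for the function $\sigma_\eta$ that corresponds to $f(e^{i\eta}z)$. We have
$$
\tau(e^{i\eta}z)-\tau(e^{-i\eta}z)=\sigma_\eta(z)-\sigma_{-\eta}(z).
$$
For $|\eta|\leq1-r$, the bound $|L_k|\leq4p/k$ and (17) give
$$
|\sigma_\eta(r)|+|\sigma_{-\eta}(r)|=2\re\bigl(L(r)-L(re^{i\eta})-\sigma(re^{i\eta})\bigr)\leq\frac{4p\eta^2}{(1-r)^2}+64\delta.
$$
Divide the arc from $r$ to $z$ into $l\geq x$ equal parts and take $\eta=\theta/(2l)$. Applying (17) to $\sigma_{\pm\eta}$ at the midpoint of each part and summing, we get
$$
|\tau(z)-\tau(r)|\leq(1+x)^5\bigl(y^2/l+64l\delta\bigr).
$$
The choice $l=\lfloor y/\sqrt\delta\rfloor+1$ (or $l\to\infty$ if $\delta=0$) shows that $|\tau(z)-\tau(r)|\leq65\sqrt Y$. The passage from $u_0$ to $u_0^*$ only changes the sign of $\tau(z)-\tau(r)$. Therefore, for $Y\leq1$,
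$$
|u_0|+|u_0^*|\leq C\sqrt Y,\qquad|u_0+u_0^*|\leq CY.\eqno(18)
$$

Next let $j\geq1$ and $b_j<1$; otherwise $u_j=0$. The map $\zeta=(z-r)/(1-rz)$ takes the zero of $B_j$ to a point $-\rho e^{i\varphi}$, $|\varphi|\leq\pi$, and the zero of $B_j^0$ to $-\rho_0$. Here $\rho_0=B_j^0(r)\geq r_0$ and $\rho=\rho_0e^{-\delta_j}\geq r_0/e$. Setting
$$
\Omega(\rho,\varphi)=1+\frac{(\rho^{-1}-\rho)e^{-i\varphi}\zeta}{1+\rho e^{-i\varphi}\zeta},
$$
we have $\omega_j=\Omega(\rho_0,0)$, $\omega_j+u_j=\Omega(\rho,\varphi)$ and $\omega_j+u_j^*=\Omega(\rho,-\varphi)$. The zeros of $B_j$ and $B_j^0$ have equal moduli, which means that
$$
\frac{|1-r\rho e^{i\varphi}|^2}{1-\rho^2}=\frac{(1-r\rho_0)^2}{1-\rho_0^2}.
$$
The numerator on the left is at least $(1-r\rho_0)^2+2r\rho(1-\cos\varphi)$. Hence $2r\rho(1-\cos\varphi)(1-\rho_0^2)\leq\rho_0^2-\rho^2$, and so
$$
\rho_0-\rho\leq\delta_j,\qquad(1-\rho_0)\varphi^2\leq C\delta_j.
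$$
On the circle $|z|=r$, we have $|\zeta|\leq x$ and $1-|\zeta|^2\geq(1+x)^{-2}$. Thus, for $r_0/e\leq\rho\leq1$,
$$
|\Omega_\rho|\leq Cx(1+x)^4,\quad|\Omega_\varphi|\leq C(1-\rho)x(1+x)^4,\quad|\Omega_{\varphi\varphi}|\leq C(1-\rho)x(1+x)^6.
$$
Changing first $\rho$ to $\rho_0$ and then $\pm\varphi$ to $0$, we obtain
$$
|u_j|+|u_j^*|\leq C\sqrt{\delta_j}\,x(1+x)^4,\qquad|u_j+u_j^*|\leq C\delta_jx(1+x)^6.\eqno(19)
$$

Since $\sum_{j\geq1}\sqrt{\delta_j}\leq\sqrt{p\delta}$, relations (18) and (19) imply that, for $Y\leq1$,
$$
\sum_{j=0}^p(|u_j|+|u_j^*|)\leq C\sqrt Y,\qquad\sum_{j=0}^p|u_j+u_j^*|\leq CY.
$$
Multiply out $(1+u_0)\prod(\omega_j+u_j)$. The terms of degree at least two in the $u_j$ contribute at most $e^S-1-S=O(Y)$, where $S=\sum|u_j|$. The linear terms contribute $O(\sqrt Y)$, and their sum with the linear terms for $f^*$ is $O(Y)$. This proves (13).

If $x$ is below a small absolute constant, then $|\omega_j|\geq1/2$. By (17) and (19),
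$$
(1+u_0)(1+u_0^*)=e^{-2\delta+O(\delta x)},\qquad(\omega_j+u_j)(\omega_j+u_j^*)=\omega_j^2(1+O(\delta_jx)).
$$
So $|ff^*|\leq|F|^2e^{-2\delta+C\delta x}$, and (14) follows.

Finally, the bound $\rho\geq r_0/e$ shows that $f$ has no zeros in the disk of radius $r_0(1-r)/e$ centered at $r$. In this disk, by Lemma 1,
$$
\log\Bigl|\frac f{f(r)}\Bigr|\leq\delta+\log\frac{F((1+r)/2)}{F(r)}\leq Cp.
$$
The Borel--Carath\'eodory and Cauchy inequalities now give (15) if $x_0$ is small enough. This completes the proof.

\begin{center}
{\bf\Large \S2. Proofs of the theorems}
\end{center}

{\it Proof of Theorem 2.} Let $a\in\mathbb R$. Inequality (4) for the set on which $\log|f|>-a$ gives
$$
\int_{-\pi}^\pi(\log|f(re^{i\theta})|+a)^+d\theta\leq\int_{-\pi}^\pi(\log|F(re^{i\theta})|+a)^+d\theta.\eqno(20)
$$
By Jensen's formula, $\log|f|$ and $\log|F|$ have the same mean over the circle. Hence (20) also holds for $-\log|f|$ and $-\log|F|$. The inequalities for the functions $\Phi(u)=(u+a)^+$ imply those for all convex nondecreasing $\Phi$ (see [7]). The pointwise bounds are obtained by taking $\Phi(u)=e^{ku}$ and letting $k\to\infty$.
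\medskip

{\it Proof of Theorem 1.} Throughout, $p$ is assumed to exceed a sufficiently large absolute constant. By Lemma 3, we may suppose that $n=N(r)$ for some $r\in(r_0,1)$. Assume that $|a_n|\geq A_n$. After a rotation,
$$
f(r)=\max_{|z|=r}|f(z)|=e^{-\delta}F(r),\qquad\delta\geq0.
$$
It suffices to show that $\delta=0$, since then $f=F$ by (13). Put
$$
v(\theta)=\frac{f(re^{i\theta})e^{-in\theta}}{F(r)},\qquad w(\theta)=\frac{F(re^{i\theta})e^{-in\theta}}{F(r)},\qquad h=\frac{1-r}{\sqrt p},
$$
so that $y=|\theta|/h$. Integrals without limits are taken with respect to $\theta$ over $[-\pi,\pi]$. In this notation, our assumption reads $|\int v|\geq\int w$.

We first record some properties of $w$. We have $|w|\leq m\leq(1+cy^2/p)^{-p}$, and the last expression decreases with $p$. Hence, for $p\geq9$,
$$
\int(1+y)^{15}m\leq Ch.\eqno(21)
$$
The choice of $r$ means that $(\log w)'(0)=0$. Further, $-(\log w)''(0)=rN'(r)\geq2pr/(1-r)^2$. Applying (15) to $F$, we see that, for $x\leq x_0$,
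$$
\log w=-Dy^2+O\Bigl(\frac{y^3}{\sqrt p}\Bigr),\qquad h^2(\log w)''=-2D+O\Bigl(\frac y{\sqrt p}\Bigr),\eqno(22)
$$
where $D$ does not depend on $\theta$ and $c\leq D\leq C$. Write $w=|w|e^{i\gamma}$. Then, for all $\theta$,
$$
|e^{i\gamma}-1|\leq Cy^3/\sqrt p.\eqno(23)
$$
For $x\leq x_0$ this follows from (22). For $x>x_0$ it is trivial, because $y^3/\sqrt p=px^3$. From (21)--(23),
$$
\int|w|-\int w\leq\frac{Ch}{\sqrt p},\qquad\int w\geq ch.\eqno(24)
$$
Finally, set
$$
\Gamma(a)=\int(\log|w|+a)^+-\int(\log|v|+a)^+ .
$$
By (20), $\Gamma(a)\geq0$ for all real $a$, and
$$
\int|w|-\int|v|=\int_{-\infty}^\infty e^{-a}\Gamma(a)\,da.\eqno(25)
$$

{\it Step 1: $v$ is close to $w$.} For $0<a<\min(\delta,1)$, the second integral in $\Gamma(a)$ vanishes, and (22) gives $\Gamma(a)\geq ca^{3/2}h$. Since $\int|v|\geq\int w$, relations (24) and (25) yield $\min(\delta,1)^{5/2}\leq C/\sqrt p$. Thus
$$
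\delta\leq Cp^{-1/5}.\eqno(26)
$$
In particular, Lemma 4 applies. Where $Y\leq1$, we have $|v-w|\leq C\sqrt Ym$. Where $Y>1$, we have $|w|\leq\sqrt Ym$. The inequality $\int|v|\leq\int|w|$ also gives
$$
\int_{Y>1}|v|\leq\int_{Y>1}|w|+\int_{Y\leq1}|v-w|.
$$
Together with (21), these estimates imply
$$
\int|v-w|\leq C\sqrt\delta\,h.\eqno(27)
$$
By (24) and (27), $|a_n/A_n-1|\leq C\sqrt\delta$. Hence the number $\lambda=|a_n|/a_n$ satisfies
$$
|\lambda-1|\leq C\sqrt\delta.\eqno(28)
$$

{\it Step 2: the decrease of the integral mean.} We prove that
$$
\int|w|-\int|v|\geq c\delta h.\eqno(29)
$$
Choose an absolute constant $y_0>1$ such that $m\leq e^{-3}$ for $y\geq y_0-1$. Suppose that $\log|v(\theta_1)|>-1$. Then Lemma 4 applies to a suitable rotation of $f$ through the angle $\theta_1$. By (15), $(\log|v|)''\geq-Ch^{-2}$ for $|\theta-\theta_1|\leq h$. Therefore $\log|v|>-2$ on an interval of length $ch\leq h$ with endpoint $\theta_1$. If $|\theta_1|\geq y_0h$, then $|w|\leq e^{-3}$ on this interval, which contradicts (26) and (27) for large $p$. So the set $\{\log|v|>-1\}$ is contained in the interval $I=[-y_0h,y_0h]$.

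On $I$ we have $|w|\geq c$. By (13), the difference $\log|v|-\log|w|$ is $O(\sqrt\delta)$ there. By (15), its third derivative is $O(h^{-3}p^{-1/2})$. Taylor's formula then shows that its second derivative is $O((\sqrt\delta+p^{-1/2})h^{-2})$. In view of (22) and (26), the function $\log|v|$ is concave on $I$.

It follows that, for $1/2\leq a\leq1$, the set $\{\log|v|>-a\}$ is a single interval $(\eta-t,\eta+t)$ with $ch\leq t\leq y_0h$. The number $-\log|v(\eta)|$ lies between $\delta$ and $1$. Applying (14) to the rotation of $f$ through the angle $\eta$, we get
$$
\log|v(\eta+\theta)|+\log|v(\eta-\theta)|\leq2\log|w(\theta)|-\delta,\qquad0\leq\theta\leq t.
$$
Consequently,
$$
\int(\log|v|+a)^+\leq\int_{-t}^t(\log|w|+a)\,d\theta-\delta t.
$$
Thus $\Gamma(a)\geq c\delta h$ for $1/2\leq a\leq1$, and (29) follows from (25).

{\it Step 3: the effect of the argument.} Let $\Lambda(\zeta)=|\zeta|-\re\zeta$. We prove that
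$$
\int\Lambda(\lambda v)\geq\int\Lambda(w)-\frac{C\delta h}{\sqrt p}.\eqno(30)
$$
Fix $\theta$. For every $\zeta$, we have $\Lambda(\bar\zeta)=\Lambda(\zeta)\geq\re((e^{-i\gamma}-1)\zeta)$, with equality at $\zeta=w(\theta)$. Therefore
$$
\frac{\Lambda(\lambda v(\theta))+\Lambda(\lambda v(-\theta))}2\geq\Lambda(w(\theta))-|e^{i\gamma}-1|\,\frac{|\lambda f+\bar\lambda f^*-2F|}{2F(r)},\eqno(31)
$$
where $f$, $f^*$ and $F$ are evaluated at $re^{i\theta}$. We have
$$
\lambda f+\bar\lambda f^*-2F=(f+f^*-2F)+(\lambda-1)(f-F)+(\bar\lambda-1)(f^*-F)-|\lambda-1|^2F.
$$
If $Y\leq1$, this expression is $O(YmF(r))$ by (13) and (28). The left-hand side of (31) is then at least $\Lambda(w)-C|e^{i\gamma}-1|Ym$. The same lower bound holds if $Y>1$, because the left-hand side is nonnegative and $\Lambda(w)\leq|e^{i\gamma}-1|m$. Integrating and using (23) and (21), we arrive at (30).

Combining (29) and (30), we obtain
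$$
\Bigl|\int v\Bigr|=\int|v|-\int\Lambda(\lambda v)\leq\int w-\Bigl(c-\frac C{\sqrt p}\Bigr)\delta h.
$$
For large $p$, this is compatible with $|\int v|\geq\int w$ only if $\delta=0$. The theorem is proved.
\medskip

{\it Proof of the Corollary.} By Hayman's regularity theorem ([12]; see also [5, Chap. 5]), for a circumferentially mean $p$-valent function the limit
$$
\alpha=\lim_{r\to1}(1-r)^{2p}\max_{|z|=r}|f(z)|
$$
exists, and $|a_n|/n^{2p-1}\to\alpha/(2p-1)!$. Hence $|a_n|/A_n\to\alpha/\alpha_0$, where $\alpha_0=\prod(1+b_j)^2$. After a rotation, there are points $z_k\to1$ with $(1-|z_k|)^{2p}|f(z_k)|\to\alpha$. Put $r=1/2$. The function
$$
\zeta\mapsto e^{-\re\ell(r)}f\Bigl(\frac{\zeta+r}{1+r\zeta}\Bigr)
$$
belongs to the class $\mathscr M(|B_1(r)|,\ldots,|B_p(r)|)$. Apply the upper bound of Theorem 2 to it at the points $\zeta_k=(z_k-r)/(1-rz_k)$. Since $(1-|\zeta_k|)/(1-|z_k|)\to(1+r)/(1-r)=3$, we obtain
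$$
3^{2p}\alpha\leq e^{\re\ell(r)}\prod_{j=1}^p(1+|B_j(r)|)^2\leq e^{L(r)}\prod_{j=1}^p(1+B_j^0(r))^2=3^{2p}\alpha_0.
$$
If $\alpha=\alpha_0$, then $\re\ell(r)=L(r)$ and $|B_j(r)|=B_j^0(r)$ for all $j$, so that $|f(r)|=F(r)$. By (13) with $\delta=0$, the function $f$ is then a rotation of $F$. The Corollary is proved.

\begin{center}
{\bf\Large References}
\end{center}

\begin{enumerate}
\item A.W. Goodman, ``Typically-real functions with assigned zeros'', \textit{Proc. Amer. Math. Soc.}, {\bf 2}, 349--357 (1951).
\item A.W. Goodman, ``Open problems on univalent and multivalent functions'', \textit{Bull. Amer. Math. Soc.}, {\bf 74}, 1035--1050 (1968).
\item W.K. Hayman and E.F. Lingham, {\it Research problems in function theory}, Springer, Cham (2019).
\item L. de Branges, ``A proof of the Bieberbach conjecture'', \textit{Acta Math.}, {\bf 154}, 137--152 (1985).
\item W.K. Hayman, {\it Multivalent functions}, 2nd ed., Cambridge Univ. Press, Cambridge (1994).
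\item V.N. Dubinin, ``Distortion theorems for circumferentially mean $p$-valent functions'', \textit{Zap. Nauchn. Semin. POMI}, {\bf 440}, 43--56 (2015).
\item A. Baernstein II, ``Integral means, univalent functions and circular symmetrization'', \textit{Acta Math.}, {\bf 133}, 139--169 (1974).
\item V. Ferone and B. Volzone, ``Symmetrization for fractional elliptic problems: a direct approach'', \textit{Arch. Ration. Mech. Anal.}, {\bf 239}, 1733--1770 (2021).
\item A. Baernstein II and B.A. Taylor, ``Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space'', \textit{Duke Math. J.}, {\bf 43}, 245--268 (1976).
\item M.S. Robertson, ``On the coefficients of a typically-real function'', \textit{Bull. Amer. Math. Soc.}, {\bf 41}, 565--572 (1935).
\item J.N. Darroch, ``On the distribution of the number of successes in independent trials'', \textit{Ann. Math. Statist.}, {\bf 35}, 1317--1321 (1964).
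\item W.K. Hayman, ``The asymptotic behaviour of $p$-valent functions'', \textit{Proc. London Math. Soc.} (3), {\bf 5}, 257--284 (1955).
\end{enumerate}

\end{document}
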